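\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\Mbar}{\overline{\cM}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\vac}{|0\rangle}
\newcommand{\lvac}{\langle 0|}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
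\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Relative Invariants of Threefolds and Integrable Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth projective threefold with $H^{>0}(\cO_Y)=0$, let $\pi$ be a birational contraction of $Y$,
and let $S$ be a smooth non-exceptional divisor such that $K_Y+S$ is $\pi$-trivial.
We show that the Donaldson--Thomas invariants of the contracted curves, relative to $S$,
form a $\tau$-function of the Kac--Wakimoto hierarchy whose ADE type is given by the contracted curves in $S$.
No torus action on $Y$ is needed.
The KP part of Zhou's conjecture on toric Fano surfaces is a special case.
\end{abstract}
\maketitle

\section{Introduction}

Many generating series of intersection numbers on moduli spaces of curves are $\tau$-functions.
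The first example is the theorem of Witten and Kontsevich \cite{Wit, Kon} on the KdV hierarchy.
Zhou \cite{Zho} showed that the triple Hodge integrals attached to one or two partitions
solve the KP and $2$-Toda hierarchies (see also \cite{Kaz, Ale}).
These integrals compute relative invariants of some simple Calabi--Yau geometries.
Guided by a remark of Dijkgraaf, Zhou conjectured that suitable invariants of any toric Fano surface,
relative to one or two toric divisors, solve the same hierarchies.
Behind this lies a more general question:
which relative invariants of Calabi--Yau geometries are $\tau$-functions, and why?

Much is now known in the toric case.
A free fermion description of the topological vertex was predicted in \cite{ADKMV},
shown to be compatible with gluing by Deng and Zhou \cite{Den-Zho},
and proved by Wang, Yang and Zhou \cite{WYZ1}.
Toric diagrams with loops, which require a sum over shifts of the K\"ahler parameters, are treated in \cite{WYZ2, Flux}.
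In this approach one first computes the invariants by localization and then recognizes the answer as a $\tau$-function.
It needs a toric geometry, and it gives hierarchies of type $A$.

In this paper we prove integrability without a torus action and without computing any invariant.
Let $Y$ be a smooth projective threefold with $H^{>0}(\cO_Y)=0$,
let $\pi: Y \to \Ybar$ be any birational contraction,
and let $S$ be a smooth non-exceptional divisor such that $K_Y+S$ is pulled back from $\Ybar$.
The curves in $S$ contracted by $\pi$ span an ADE root lattice.
We take the Donaldson--Thomas partition function of the contracted curve classes relative to $S$,
and sum it over all twists by divisors contracted to points.
Our main result, Theorem \ref{thm:Main}, says that this sum lies in the loop group orbit of the vacuum in the basic representation.
Hence it satisfies all the Hirota equations of the homogeneous hierarchy of Kac and Wakimoto \cite{Kac-Wak}.
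The times record the contact orders with $S$, and all types $A$, $D$, $E$ occur.
The same holds for descendent invariants (Theorem \ref{thm:Desc}).
In type $A_1$, together with the Gromov--Witten/Donaldson--Thomas correspondence for toric pairs \cite{Mau-Ran},
this proves the one-divisor part of Zhou's conjecture (Theorem \ref{thm:Fano}).
We do not prove the two-divisor part.

The reason for integrability is a dimension count in rank two.
There is a compact moduli space of framed rank two sheaves with a $\bC^*$-action on the framing,
and the leading term of its localization formula is $\tau \otimes \tau$.
Classes of degree less than the virtual dimension integrate to zero.
We show by a vertex operator argument that this vanishing alone forces $\tau$ to be a $\tau$-function.

Several earlier ideas enter.
Bilinear equations were derived from vanishing by degree by Nakajima and Yoshioka \cite{Nak-Yos}, for instantons on a blowup.
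The factorization of rank two theory under a framing torus is used systematically in \cite{Oko}.
Nakajima \cite{Nak} showed that rank $r$ sheaves on ADE surfaces give level $r$ representations,
and Maulik and Okounkov \cite{Mau-Oko} related Lagrangian residues to tensor products;
this suggests the statement of our theorem, although the proof does not use it.
Affine Lie algebras appear in the Donaldson--Thomas theory of $A_n \times \bP^1$ in \cite{Mau-Obl}.
The interpretation of direct sums of sheaves as operator products is due to Joyce \cite{Joy}.

The paper is organized as follows.
Section \ref{sec:Pre} recalls the basic representation and its $\tau$-functions.
In Section \ref{sec:Criterion} we prove the vanishing criterion.
In Section \ref{sec:Framed} we construct the moduli spaces of framed sheaves.
The main theorem is stated and proved in Section \ref{sec:Main}.
Section \ref{sec:Fano} treats toric Fano surfaces and ends with a conjecture for two divisors.

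\section{Preliminaries on Integrable Hierarchies}
\label{sec:Pre}

The facts in this section can be found in \cite{Fre-Kac, Kac, Kac-Wak, Kac-Leu}.

\subsection{The basic representation}

Let $Q$ be a direct sum of ADE root lattices, with positive definite form $(\,,\,)$.
Let $\fg$ be the corresponding Lie algebra, and let $\fh = Q \otimes \bC$.
Fix a bimultiplicative function $\epsilon: Q \times Q \to \{\pm 1\}$ with
$\epsilon(\alpha, \beta)\epsilon(\beta, \alpha) = (-1)^{(\alpha, \beta)}$.
The lattice vertex algebra is
$$V = \bigoplus_{\alpha \in Q} V[\alpha], \qquad
V[\alpha] = \bC[h_{-k}: h \in \fh, \, k \geq 1]\, e^{\alpha},$$
where $[h_k, h'_l] = k(h, h')\delta_{k, -l}$ and $h_0$ acts on $V[\alpha]$ by $(h, \alpha)$.
We call $\alpha$ the {\em charge}, and write $\vac = e^0$.
The {\em weight} $L_0$ is defined by giving $h_{-k}$ weight $k$ and $e^\alpha$ weight $(\alpha, \alpha)/2$.
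Let $V_N$ be the subspace of weight $N$.

Write $a(z)$ for the field of $a \in V$. On $V[\beta]$ one has
\begin{equation} \label{eqn:Vertex}
e^{\alpha}(z) = \epsilon(\alpha, \beta) z^{(\alpha, \beta)} e^{\alpha}
\exp\Big(\sum_{k \geq 1} \frac{\alpha_{-k}}{k}z^k\Big)
\exp\Big(-\sum_{k \geq 1} \frac{\alpha_{k}}{k}z^{-k}\Big).
\end{equation}
By the Frenkel--Kac theorem, $V_1 = \fg$,
and the modes of the fields $A(z) = \sum A_n z^{-n-1}$, $A \in \fg$,
make $V$ the basic representation of the affine algebra $\hat{\fg}$.
Let $\hat{\fg}_-$ be the span of the $A_n$ with $n < 0$.

For $t = (t_1, t_2, \dots)$ with $t_k \in \fh$, let $\Gamma_+(t) = \exp(\sum_k (t_k)_k)$.
We identify $a \in V[\alpha]$ with the polynomial $\langle \alpha|\Gamma_+(t)a\rangle$,
where $\langle \alpha|$ takes the coefficient of $e^\alpha$.
Give $t_k$ degree $k$.
Then polynomials of degree $n$ correspond to vectors of weight $n + (\alpha, \alpha)/2$.

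\subsection{The $\tau$-functions}
\label{sec:Tau}

Let $R = \prod_{d \geq 0} R_d$ be a complete graded commutative $\bC$-algebra.
We call $\tau \in \prod_d V \otimes R_d$ a {\em $\tau$-function of type $Q$} if
\begin{equation} \label{eqn:Orbit}
\tau = c \cdot \exp(\mathsf{A})\vac \qquad \text{for some } c \in R^{\times}, \;\;
\mathsf{A} \in \prod_{d > 0} \hat{\fg}_- \otimes R_d.
\end{equation}
Then $\tau \otimes \tau$ lies in the $\hat{\fg}$-submodule generated by $\vac \otimes \vac$.
Written in terms of the charge components $\tau_{\alpha}(t)$,
this condition is the system of Hirota equations of the homogeneous Kac--Wakimoto hierarchy.

In type $A_{n-1}$ the hierarchy is a reduction of the $n$-component KP hierarchy.
In particular, let $Q = \bZ\alpha$ be of type $A_1$, and put $t_k = s_k\alpha/2$.
Then each $\tau_{m\alpha}$ is a $\tau$-function of the KP hierarchy in $s_1, s_2, \dots$,
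and the sequence $\{\tau_{m\alpha}\}$ solves the Toda chain hierarchy. Its first equation is
\begin{equation} \label{eqn:Toda}
\frac{\partial^2 \log \tau_0}{\partial s_1^2} = \epsilon(\alpha, -\alpha)\frac{\tau_{\alpha}\tau_{-\alpha}}{\tau_0^2}.
\end{equation}

\subsection{Vertex operators at two points}

Define
$$\Psi: V \otimes V \to \prod_{N} V_N, \qquad \Psi(b \otimes b') = b(1)b'.$$
Let $a \in V$, and let $\varphi$ be a rational function of $z$ with poles only at $0, 1, \infty$.
Let $a[\varphi]$ be the operator
$$a[\varphi] = \Res_{z=0} \varphi(1+z)a(z) \otimes 1 + 1 \otimes \Res_{z=0}\varphi(z)a(z)$$
on $V \otimes V$.
Let $a[\varphi]_{\infty}$ be the coefficient of $z^{-1}$ in $\varphi(z)a(z)$, where $\varphi$ is expanded at infinity.
It acts on $\prod_N V_N$. The Borcherds identity says that
\begin{equation} \label{eqn:Borcherds}
\Psi \circ a[\varphi] = a[\varphi]_{\infty} \circ \Psi.
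\end{equation}

\section{A Vanishing Criterion for $\tau$-Functions}
\label{sec:Criterion}

\subsection{The subspace $\cG$}

Say that $\eta \in V \otimes V$ is {\em $N$-regular} if all its components have total weight at most $N$,
and all components of $\Psi(\eta)$ have weight at least $2N$.
Let $\eta_N$ denote its component of weight $N$, and set
$$\cG_N = \{(1 \otimes (-1)^{L_0})\eta_N: \; \eta \text{ is $N$-regular}\}, \qquad \cG = \bigoplus_N \cG_N.$$
Throughout this section $w = z(z-1)$.

\begin{lemma} \label{lm:Submodule}
The space $\cG$ is a $\hat{\fg}$-submodule of $V \otimes V$ containing $\vac \otimes \vac$.
\end{lemma}

\begin{proof}
The vector $\vac \otimes \vac$ is $0$-regular.
The leading terms of $w^n$ at $1$, $0$ and $\infty$ are $(z-1)^n$, $(-z)^n$ and $z^{2n}$.
So for $A \in \fg$ the operator $A[w^n]$ equals $A_n \otimes 1 + (-1)^n \otimes A_n$
plus terms which lower the weight by more than $n$,
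while $A[w^n]_{\infty}$ lowers the weight by at most $2n$.
By (\ref{eqn:Borcherds}), $A[w^n]$ takes $N$-regular vectors to $(N-n)$-regular vectors.
On $\cG$ it induces $A_n \otimes 1 + 1 \otimes A_n$.
\end{proof}

We do not need to determine $\cG$. The following linearized statement is enough.

\begin{proposition} \label{prop:Linear}
If $\xi \otimes \vac + \vac \otimes \xi \in \cG$, then $\xi \in \bC\vac + \hat{\fg}_-\vac$.
\end{proposition}

\begin{proof}
Let $T$ be the space of all such $\xi$, and let $T' = \bC\vac + \hat{\fg}_-\vac$.
By Lemma \ref{lm:Submodule}, $T$ is graded, contains $T'$, and is preserved by the $A_n$ with $n \geq 0$.
Suppose $T \neq T'$, and let $N \geq 2$ be the least weight in which they differ.
The $\fg$-module $T_N/T'_N$ has its $\fh$-weights in the root lattice, so its zero weight space is nonzero.
Choose $\xi \in T_N \setminus T'_N$ of charge $0$. By minimality,
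\begin{equation} \label{eqn:Minimal}
A_n\xi \in T' \qquad \text{for all } A \in \fg, \; n \geq 1.
\end{equation}
Taking $A \in \fh$, we see that $\xi$ is at most quadratic in the $h_{-k}$.
The linear part lies in $T'$, so we may assume that $\xi$ is purely quadratic.
Let $\eta$ be an $N$-regular vector with
$\eta_N = \xi \otimes \vac + (-1)^N \vac \otimes \xi$.

{\em Step 1: $N \geq 3$.}
The map $\Psi$ takes vectors of weight at most $1$ to series with components in $T'$.
So if $N = 2$, the weight $2$ component of $\Psi(\eta)$ is $2\xi$ modulo $T'$.
This component vanishes, a contradiction.

{\em Step 2: the form of $\xi$.}
Define $C_1, \dots, C_{N-1} \in \mathrm{End}(\fh)$ by
$$h_{N-b}\,\xi = (N-b)(C_bh)_{-b}\vac.$$
Then $C_{N-b}$ is the transpose of $C_b$.
For a root $\alpha$, write $\exp(\sum_k \alpha_{-k}z^k/k) = \sum_m S_mz^m$.
The part of $T'$ of charge $\alpha$ and weight $m+1$ is $\bC S_me^{\alpha}$.
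By (\ref{eqn:Vertex}), condition (\ref{eqn:Minimal}) for $A = e^{\alpha}$ and $n = N-1-m$ reads
\begin{equation} \label{eqn:Schur}
\sum_{b=1}^m S_{m-b} \cdot (C_b\alpha)_{-b} \in \bC S_m, \qquad 1 \leq m \leq N-2.
\end{equation}
For $m = 1$ this says that every root is an eigenvector of $C_1$.
Hence $C_1$ is a scalar $c_i$ on each irreducible summand $Q_i$ of $Q$.

Suppose $2 \leq m \leq N-2$ and $C_b = C_1$ for $b < m$.
Since $\sum_{b=1}^m S_{m-b}\alpha_{-b} = mS_m$, (\ref{eqn:Schur}) gives $((C_m - C_1)\alpha)_{-m} \in \bC S_m$.
But $S_m$ contains the monomial $\alpha_{-1}^m$, so $C_m = C_1$.
Finally $C_{N-1} = C_1$ by transposition. Therefore
$$\xi = \sum_i c_i L^{(i)}_{-N}\vac,$$
where $\omega_i(z) = \sum L^{(i)}_nz^{-n-2}$ is the Virasoro field of $Q_i$.
Its central charge is the rank $r_i$ of $Q_i$.

{\em Step 3: $c_i = 0$.}
Call the eigenvalue of $L_0^{(i)}$ on $V \otimes V$ the $i$-weight. Put
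$$\theta = (2z-1)w, \qquad \cD = \omega_i[\theta], \qquad F(y) = y\prod_{j=2}^{N-1}(y-j),$$
and consider the linear functional $\Lambda = \lvac \Psi \circ F(\cD)$.
Since $\theta$ is cubic and $\deg F = N-1$,
the operator $F(\omega_i[\theta]_{\infty})$ lowers the weight by at most $2N-2$.
So $\Lambda(\eta) = 0$ by (\ref{eqn:Borcherds}).

We claim that $\Lambda$ vanishes on vectors of $i$-weight less than $N$.
The function $\theta$ vanishes at $0$ and $1$ with derivative $1$.
So $\cD$ is the $i$-weight operator plus terms which lower the $i$-weight,
and $\prod_{j=2}^{N-1}(\cD - j)$ takes such a vector to one of $i$-weight at most $1$.
The remaining factor $\cD$ kills the vectors of $i$-weight $0$ and fixes those of $i$-weight $1$.
The latter form a sum of adjoint representations of the $i$-th simple factor of $\fg$,
on which the invariant functional $\lvac\Psi$ vanishes. This proves the claim.

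Now let $\varphi = (2z-1)^{2N+1}w^{1-N}$ and $\zeta = \omega_i[\varphi](\vac \otimes \vac)$.
The top component of $\zeta$ is $L^{(i)}_{-N}\vac \otimes \vac + (-1)^N\vac \otimes L^{(i)}_{-N}\vac$.
So $\eta - c_i\zeta$ has $i$-weight less than $N$, and therefore $c_i\Lambda(\zeta) = 0$.
One checks that $\theta'\varphi - \theta\varphi' = N\varphi$ and $\theta''' = 12$.
The Virasoro relations then give
$$\cD\zeta = N\zeta + \kappa\, \vac \otimes \vac, \qquad
\kappa = r_i(\Res_0 + \Res_1)\varphi\, dz = 2r_i\binom{N}{2}4^{N-2},$$
because $\varphi\,dz = (1+4w)^Nw^{1-N}dw$.
Also $\lvac\Psi(\zeta)\rangle = \lvac \omega_i[\varphi]_{\infty}\vac = 0$.
Hence $\Lambda(\zeta) = F(N)\kappa/N \neq 0$.
Thus every $c_i$ is zero and $\xi = 0$, a contradiction.
\end{proof}

\subsection{The criterion}

\begin{theorem} \label{thm:Criterion}
Let $\tau \in \prod_d V \otimes R_d$ have degree zero part $c_0\vac$, with $c_0 \in R_0^{\times}$.
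If $\tau \otimes \tau \in \prod_d \cG \otimes R_d$, then $\tau$ is a $\tau$-function of type $Q$.
\end{theorem}

\begin{proof}
We may assume $c_0 = 1$.
Suppose $\tau = \vac + \xi + \cdots$, where $\xi \in V \otimes R_d$, $d > 0$, and the omitted terms have higher degree.
The degree $d$ part of $\tau \otimes \tau$ is $\xi \otimes \vac + \vac \otimes \xi$.
By Proposition \ref{prop:Linear}, $\xi = (c + \mathsf{A})\vac$ with $c \in R_d$ and $\mathsf{A} \in \hat{\fg}_- \otimes R_d$.
The vector $e^{-c-\mathsf{A}}\tau$ equals $\vac$ up to and including degree $d$.
It again satisfies the hypothesis, by Lemma \ref{lm:Submodule}.
Induction on $d$ and the Campbell--Hausdorff formula give (\ref{eqn:Orbit}).
\end{proof}

The next lemma describes elements of $\cG$ in the form in which localization produces them.
For $f(z) = \sum_{k \geq 1} f_kz^k$ with $f_k \in \fh$, define $f^+ = (f_1^+, f_2^+, \dots)$ by
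$$f(1+z) = f(1) + \sum_{k \geq 1} f_k^+z^k.$$

\begin{lemma} \label{lm:Polynomial}
Fix $\delta \in Q$.
Let $\rho = \sum_{\alpha+\beta = \delta}\rho_{\alpha, \beta}(t, t')$, with $\rho_{\alpha, \beta} \in V[\alpha] \otimes V[\beta]$,
have weight at most $N$. Suppose that the formal series
\begin{equation} \label{eqn:Phi}
\sum_{\alpha+\beta = \delta} e^{(f(1), \alpha)}\rho_{\alpha, \beta}(f^+, f)
\end{equation}
has no terms of degree less than $2N - (\delta, \delta)/2$, where $\deg f_k = k$. Then
$$\sum_{\alpha + \beta = \delta} \epsilon(\alpha, \beta)\,(1 \otimes (-1)^{L_0})(\rho_{\alpha, \beta})_N \in \cG.$$
\end{lemma}

\begin{proof}
On $V[\alpha] \otimes V[\beta]$, the map $\langle\delta|\Psi$ is a linear functional on polynomials in $t, t'$
which sends $1$ to $\epsilon(\alpha, \beta)$.
So it has the form $\eta \mapsto \epsilon(\alpha, \beta)(U_{\alpha, \beta}\eta)(0, 0)$,
where $U_{\alpha, \beta}$ is a formal differential operator with constant coefficients and constant term $1$.
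This operator is invertible and commutes with translations, and $U_{\alpha, \beta} - 1$ lowers the weight.
Exponentiating (\ref{eqn:Borcherds}) for the fields $h(z)$ and polynomial $\varphi$, we get
$$\langle\delta|\Gamma_+(f)\Psi(\eta)\rangle = \epsilon(\alpha, \beta)e^{(f(1), \alpha)}(U_{\alpha, \beta}\eta)(f^+, f).$$
Take $\eta = \sum \epsilon(\alpha, \beta)U_{\alpha, \beta}^{-1}\rho_{\alpha, \beta}$.
Then $\Psi(\eta)$ has charge $\delta$ and corresponds to the series (\ref{eqn:Phi}). So $\eta$ is $N$-regular.
\end{proof}

\section{Framed Sheaves on Expanded Pairs}
\label{sec:Framed}

\subsection{The geometry}
\label{sec:Setting}

We work over $\bC$, with the following data.
\begin{itemize}
\item[(i)] $Y$ is a smooth projective threefold with $H^i(\cO_Y) = 0$ for $i > 0$.
\item[(ii)] $\pi: Y \to \Ybar$ is a birational morphism to a normal projective variety.
\item[(iii)] $S \subset Y$ is a smooth irreducible divisor which is not $\pi$-exceptional,
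and $\omega_Y(S)$ is the pull-back of a line bundle on $\Ybar$.
\end{itemize}
The curves in $S$ contracted by $\pi$ span a negative definite lattice on which $K_S$ vanishes.
With the sign of the form reversed, this is an ADE root lattice $Q \subset H^2(S)$.
Grauert--Riemenschneider vanishing for $\omega_Y$ and $\omega_S$ gives $R^i\pi_*\omega_Y(S) = 0$ for $i > 0$.
So $R\pi_*\cO_Y = \cO_{\Ybar}$, that is, $\Ybar$ has rational singularities.

Call a divisor on $Y$ {\em contracted} if $\pi$ maps its support to a finite set.
Fix an ample class $H$ on $Y$.
By the Hodge index theorem, $-D^2 \cdot H$ is positive definite on contracted divisors $D$.

In order to frame sheaves, in this section we blow up $Y$ and $\Ybar$ at a general point.
Conditions (i)--(iii) are preserved. Let $P \cong \bP^2$ be the exceptional divisor, so that $H^*(\cO_Y(-P)) = 0$.

An {\em expansion} $p: \tY \to Y$ is obtained by attaching chains of $\bP^1$-bundles, called bubbles, along $S$ and $P$ \cite{Li-Wu}.
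Let $\tS$ and $\tP$ be the divisors at the ends of the chains.
We call them, and the components of the singular locus, the {\em special divisors}.
Put $\tilde{\pi} = \pi p$. One has
$$R\tilde{\pi}_*\cO_{\tY} = \cO_{\Ybar}, \qquad \omega_{\tY}(\tS + \tP) = p^*\omega_Y(S+P).$$
Expansions form a smooth Artin stack $\cT$ of dimension $0$.
An expansion with $k$ bubbles has automorphism group $(\bC^*)^k$.

A sheaf $G$ on $\tY$ is {\em normal} if $\Tor_1(G, \cO_{\Delta}) = 0$ for every special divisor $\Delta$.
Then $G$ is flat over the node or line transversal to $\Delta$, and hence is a perfect complex.
We use the theorem of Li and Wu \cite[\S 4]{Li-Wu}:
{\em for a vector bundle $W$ on $Y$, the normal quotients of $p^*W$ with finite automorphism group
and fixed Hilbert polynomial with respect to $p^*H$ form a proper Deligne--Mumford stack.}

\subsection{The moduli spaces}

A {\em framed sheaf} of rank $r$ consists of an expansion $\tY$, a sheaf $G$ on it,
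and an isomorphism $G|_{\tP} \cong \cO^r$, such that:
\begin{itemize}
\item[(a)] $G$ is torsion-free and normal, and its restrictions to the special divisors are torsion-free;
\item[(b)] $G$ is trivial on the complement of finitely many fibers of $\tilde{\pi}$;
\item[(c)] the automorphism group of these data is finite.
\end{itemize}
There is a unique trivialization in (b) which agrees with the framing.
We use it to regard $G$ as a sheaf of $r$-tuples of rational functions.
The {\em type} of $G$ is the triple
$$\gamma = [Rp_*G] - r[\cO_Y] \in K_{\mathrm{num}}(Y), \qquad
\delta = c_1(G|_{\tS}) \in Q, \qquad N = -\ch_2(G|_{\tS}).$$

\begin{proposition} \label{prop:Proper}
Framed sheaves of a fixed type form a proper Deligne--Mumford stack $\cM_r(\gamma, \delta, N)$.
It is open in the stack of all sheaves on expansions with a trivialization along $\tP$.
\end{proposition}

\begin{proof}
{\em Openness.}
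Conditions (a) and (c) are open.
Let $\Sigma \subset \Ybar$ be a general very ample divisor, and let $\widetilde{\Sigma} = \tilde{\pi}^{-1}(\Sigma)$.
By (i) and Kawamata--Viehweg vanishing,
\begin{equation} \label{eqn:H1}
H^1(\Sigma, \cO(-m\Sigma)) = 0, \qquad m \geq 0.
\end{equation}
Since $R\tilde{\pi}_*\cO_{\widetilde{\Sigma}} = \cO_{\Sigma}$, triviality on $\widetilde{\Sigma}$ is an open condition.
A sheaf satisfying (b) is trivial on $\widetilde{\Sigma}$ for general $\Sigma$.

Conversely, let $G$ be torsion-free and trivial on $\widetilde{\Sigma}$.
Nakayama's lemma gives $R^1\tilde{\pi}_*G = 0$ near $\Sigma$, so the trivializing sections lift locally on $\Ybar$.
Thus near $\Sigma$ the reflexive sheaf $E = (\tilde{\pi}_*G)^{\vee\vee}$ is locally free, $G = \tilde{\pi}^*E$,
and $E|_{\Sigma}$ is trivial.
We have $H^1(E(-m\Sigma)) = 0$ for $m \gg 0$ because $E$ is reflexive, and then for $m = 1$ by (\ref{eqn:H1}).
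So the trivialization lifts to a map $\cO^r \to E$.
It is an isomorphism near $\Sigma$, hence outside a finite set. This proves (b).

{\em Embedding in a vector bundle.}
Let $B \subset \Ybar$ be the finite set of images of the contracted divisors of $Y$ and of the contracted curves of $S$.
Only over $B$ can $\tilde{\pi}$ have a two-dimensional fiber.
Let $\Theta$ be the pull-back to $Y$ of an effective Cartier divisor which contains $B$ but neither $\pi(S)$ nor $\pi(P)$.
Put $W_m = \cO_Y(m\Theta)^r$.
By (b), every framed sheaf is a subsheaf of $p^*W_m$ for large $m$.
Conditions (a) and (c) say exactly that $p^*W_m/G$ is normal with finite automorphism group.

{\em Boundedness.}
We show that $m$ can be chosen to depend only on the type.
Let $Y^0 = Y, Y^1, \dots$ be the components of $\tY$.
An ordering of the $r$ coordinates filters $G|_{Y^j}$ with rank one quotients $\cO(D_{ji}) \otimes I_{Z_{ji}}$.
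The last quotient is the image of $G|_{Y^j}$ under the last coordinate.
So it suffices to bound the $D_{ji}$, for all orderings.
The $D_{0i}$ are contracted divisors.
On a bubble over $P$ we have $D_{ji} = 0$, and on a bubble over $S$ the divisor $D_{ji}$ is the pull-back of some $\alpha_{ji} \in Q$.
By Riemann--Roch,
$$-\ch_2(\gamma) \cdot H = -\frac{1}{2}\sum_i D_{0i}^2 \cdot H + \sum_{j, i} Z_{ji} \cdot p^*H.$$
This bounds the $D_{0i}$ and the sum $\sum Z_{ji} \cdot p^*H$.
For a bubble $Y^j$ over $S$, with special divisors $S^{j-1}$ and $S^j$, put
$$N_j = -\ch_2(G|_{S^j}) = \sum_i \Big(\frac{1}{2}(\alpha_{ji}, \alpha_{ji}) + Z_{ji} \cdot S^j\Big).$$
Since $S^j - S^{j-1} = p^*S$ on $Y^j$, we have $N_j - N_{j-1} = \sum_i Z_{ji} \cdot p^*S$.
The last $N_j$ is $N$, so all the $N_j$ are bounded.
The class $S^j + c\,p^*H$ is nef on $Y^j$ for a fixed constant $c$, so the $Z_{ji} \cdot S^j$ are bounded below.
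Hence the $\alpha_{ji}$ are bounded.
It follows that $\cM_r(\gamma, \delta, N)$ is the image of a constructible subset of one Li--Wu stack, so it is of finite type.

{\em Existence of limits.}
Let $C$ be the spectrum of a discrete valuation ring, and take a framed sheaf over its generic point.
Embed it in some $p^*W_m$.
After a base change, the Li--Wu theorem extends the quotient over $C$. Let $G$ be the kernel.
Away from the preimage of a subset of $\Ybar \times C$ which is finite over $C$,
the flat quotients $p^*W_m/G$ and $p^*W_m/\cO^r$ have the same generic fiber, so they coincide.
For the same reason they coincide on $\tP$. Thus $G$ is a family of framed sheaves.

{\em Uniqueness of limits.}
Let $G$ be any family of framed sheaves over $C$.
As in the first step, $G$ is the pull-back of a vector bundle $E$ over an open set $U \subset \Ybar \times C$ containing $\Sigma \times C$.
The complement of $U$ is finite over $C$, and $E$ is trivial on both fibers of $U$.
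So $H^0(U, E)$ is free of rank $r$ over $\cO_C$,
and its reduction injects into the $r$-dimensional space of sections on the closed fiber.
A basis therefore trivializes $E$.
The poles of $G$ in this trivialization lie over $B \times C$, so $G \subset p^*W_m$ for large $m$.
The inclusion is injective on fibers, so the quotient is flat.
Uniqueness now follows from the separatedness of the Li--Wu stack.
\end{proof}

\subsection{Virtual dimensions}

\begin{proposition} \label{prop:Virtual}
The stack $\cM_r(\gamma, \delta, N)$ has a perfect obstruction theory relative to $\cT$,
with virtual tangent space $R\Hom(G, G(-\tP))[1]$. Its virtual dimension is
$$rN - \tfrac{1}{2}(\delta, \delta).$$
Suppose that $\bC^*$ acts on $\tY$ by automorphisms of the expansion and on $\cO^r$ by a representation,
and that $G$ and its framing are equivariant.
Then the character $\mathsf{T}$ of the virtual tangent space satisfies
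\begin{equation} \label{eqn:Duality}
\mathsf{T} + \mathsf{T}^* = \chi_{\tS}(\cO^r, \cO^r) - \chi_{\tS}(G|_{\tS}, G|_{\tS}).
\end{equation}
\end{proposition}

\begin{proof}
By openness, the stack inherits the derived structure of the moduli stack of sheaves trivialized along $\tP$.
Its relative tangent complex is the one stated.
We have $\Hom(G, G(-\tP)) = 0$, because an endomorphism of $G$ is a constant matrix.
The space $\Ext^3(G, G(-\tP))$ is dual to $\Hom(G, G \otimes \omega_{\tY}(\tP))$.
An element of the latter is a matrix of sections of $\tilde{\pi}_*\omega_{\tY}(\tP) = \omega_{\Ybar}(P)$, defined outside a finite set.
This sheaf is reflexive, and it has no sections since $H^3(\cO_Y(-P)) = 0$.
So only $\Ext^1$ and $\Ext^2$ survive, and the derived stack is quasi-smooth.

For a line bundle $L$ on $\tY$ put $d(L) = \chi(\cO^r, \cO^r \otimes L) - \chi(G, G \otimes L)$.
By (b), $d(L)$ does not change when $L$ is twisted by a pull-back from $\Ybar$.
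Because of the framing, it does not change under a twist by $\cO(\tP)$ either.
Thus $\mathsf{T} = d(\cO)$, and Serre duality gives $\mathsf{T}^* = -d(\omega_{\tY}) = -d(\cO(-\tS))$.
This is (\ref{eqn:Duality}).
By Riemann--Roch the right side of (\ref{eqn:Duality}) has rank $2rN - (\delta, \delta)$.
\end{proof}

\subsection{Rank one}
\label{sec:RankOne}

For $r = 1$ the divisors $D_{j1}$ above agree along the special divisors.
So $G = p^*\cO(D) \otimes I_Z$, where $D$ is a contracted divisor
and $Z$ is a normal subscheme of dimension at most one whose class $\beta$ is contracted by $\pi$.
Conversely every such sheaf satisfies (b), and $Z$ misses $\tP$.
A framing of $I_Z$ is the same as a trivialization of its determinant,
and $R\Hom(I_Z, I_Z(-\tP))$ is the traceless part of $R\Hom(I_Z, I_Z)$.
Hence $\cM_1$ is the usual moduli space of relative ideal sheaves \cite{MNOP, Li-Wu}, with its usual virtual class.
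Its virtual dimension is $n = S \cdot \beta$, which is also the length of $Z \cap \tS$.

\section{Relative Invariants and ADE Hierarchies}
\label{sec:Main}

\subsection{The relative partition function}

Let $(Y, S, \pi)$ satisfy (i)--(iii) of Section \ref{sec:Setting}.
For a numerical curve class $\beta$ with $\pi_*\beta = 0$,
let $I_m(Y/S, \beta)$ be the moduli space of relative ideal sheaves with $\chi(\cO_Z) = m$.
It has virtual dimension $n = S \cdot \beta$, and it maps to the Hilbert scheme $S^{[n]}$.
Let $\cZ \subset S^{[n]} \times S$ be the universal subscheme. For $h \in \fh$ and $k \geq 1$, let
$$J_k(h) = k!\int_S \ch_{k+1}(\cO_{\cZ}) \cdot h \in H^{2k}(S^{[n]}).$$
Define
$$Z(t; q, v) = \sum_{\pi_*\beta = 0}\sum_m q^mv^{\beta}\int_{[I_m(Y/S, \beta)]^{\vir}} \exp\Big(\sum_{k \geq 1} J_k(t_k)\Big).$$

Relative invariants are usually indexed by the monomials in Nakajima's operators $\fa_{-k}(h)$,
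where $\fa_{-k}(h)$ imposes a contact of order $k$ at a point of the cycle $h$.
The next lemma shows that $Z$ is the generating series of these invariants.

\begin{lemma} \label{lm:Nakajima}
If $\mu_1 + \dots + \mu_l = n$, then the classes
$$\prod_i J_{\mu_i}(h_i) \qquad \text{and} \qquad (-1)^{n-l}\prod_i \fa_{-\mu_i}(h_i) \cdot 1$$
have the same pull-back to $I_m(Y/S, \beta)$.
\end{lemma}

\begin{proof}
The subschemes $Z \cap \tS$ are supported on the intersection of $S$ with the exceptional locus of $\pi$,
which has complex dimension at most one.
A class in $H^{\geq 3}(S)$ is represented by a cycle disjoint from this set.
So Nakajima monomials and tautological classes which involve such a class pull back to zero.
Modulo these, $J_k(h)$ is the class $k!\,G_{k-1}(h, n)$ of Li, Qin and Wang.

By \cite[Theorem 4.1]{LQW}, the product $\prod_i G_{\mu_i-1}(h_i, n)$ is a combination of Nakajima monomials indexed by set partitions of $\{1, \dots, l\}$.
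A block $I$ contributes operators of total order at most $\sum_{i \in I}\mu_i$.
They are applied to a diagonal push-forward of the product of the $h_i$, $i \in I$, with one of $1$, $K_S$, $K_S^2$, $c_2(S)$.
The remaining factors are $\fa_{-1}(1)$.
If no class of degree at least $3$ occurs, each block contributes either a scalar,
or a single $\fa_{-k}(h_i)$ with $I = \{i\}$ and $k \leq \mu_i$.
By cohomological degree only $\prod_i \fa_{-\mu_i}(h_i) \cdot 1$ remains.
Its coefficient is $\prod_i (-1)^{\mu_i-1}/\mu_i!$ by \cite[Theorem 2.1(v)]{LQW}.
\end{proof}

\subsection{The sum over divisors}

Let $\Gamma \subset K_{\mathrm{num}}(Y)$ be generated by the sheaves supported on fibers of $\pi$. For $\gamma \in \Gamma$ put
$$\alpha(\gamma) = c_1(\gamma)|_S \in Q, \qquad N(\gamma) = -\ch_2(\gamma) \cdot S.$$
By (iii) and Serre duality, the Euler form satisfies
\begin{equation} \label{eqn:Euler}
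\chi(\gamma, \gamma') + \chi(\gamma', \gamma) = (\alpha(\gamma), \alpha(\gamma')), \qquad
\chi(\cO, \gamma) + \chi(\gamma, \cO) = -N(\gamma).
\end{equation}
Hence the product
\begin{equation} \label{eqn:Product}
x^{\gamma}x^{\gamma'} = (-1)^{\chi(\gamma, \gamma')}\epsilon(\alpha(\gamma), \alpha(\gamma'))\,x^{\gamma+\gamma'}
\end{equation}
is commutative and associative.
For a subscheme $Z$ of class $\beta$ with $\chi(\cO_Z) = m$, we identify $x^{-[\cO_Z]}$ with $q^mv^{\beta}$.
Give $x^{\gamma}$ the degree $-2\ch_2(\gamma) \cdot H$.
Let $R_d$ be the $\bC((q))$-span of the monomials of degree $d$, and let $R = \prod_{d \geq 0} R_d$.

Define
\begin{equation} \label{eqn:TauDef}
\tau_{Y/S} = \sum_{D \text{ contracted}} x^{[\cO(D)] - [\cO]}\; Z(t; q, (-q)^Dv)\; e^{D|_S},
\end{equation}
where $(-q)^Dv$ denotes the substitution $v^{\beta} \mapsto (-q)^{D \cdot \beta}v^{\beta}$.
By (\ref{eqn:Product}) this can be written as $\tau_{Y/S} = \sum_{\gamma} x^{\gamma}\tau_{\gamma}$.
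Here $\gamma = [\cO(D) \otimes I_Z] - [\cO]$, and $\tau_{\gamma}$ is the integral of $\exp(\sum J_k(t_k))$ over $I_m(Y/S, \beta)$.
It is a vector of charge $\alpha(\gamma)$ and weight $N(\gamma)$.

The degree of this $x^{\gamma}$ is $-D^2 \cdot H + 2\beta \cdot H$.
So only finitely many pairs $(D, \beta)$ occur in each degree, and $\tau_{Y/S} \in \prod_d V \otimes R_d$.
The degree zero part is $(1 + O(q))\vac$.

\subsection{Relative invariants and the Kac--Wakimoto hierarchy}

We come to the main result.

\begin{theorem} \label{thm:Main}
For every $(Y, S, \pi)$ satisfying {\rm (i)--(iii)}, the series $\tau_{Y/S}$ is a $\tau$-function of type $Q$.
That is, $\tau_{Y/S} = c \cdot \exp(\mathsf{A})\vac$ as in {\rm (\ref{eqn:Orbit})}.
In particular it satisfies all the equations of the homogeneous Kac--Wakimoto hierarchy.
\end{theorem}

\begin{proof}
Degenerate $Y$ to the normal cone of a general point.
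No contracted curve passes through this point.
So by the degeneration formula \cite{MNOP, Li-Wu}, passing to the blowup relative to $S \cup P$
multiplies $Z$ by a unit of $\bC[[q]]$.
We may therefore use the spaces of Section \ref{sec:Framed}.
By Theorem \ref{thm:Criterion}, it suffices to show for each $\gamma \in \Gamma$ that
\begin{equation} \label{eqn:Goal}
\sum_{\gamma_1+\gamma_2 = \gamma}(-1)^{\chi(\gamma_1, \gamma_2)}\epsilon(\alpha(\gamma_1), \alpha(\gamma_2))\,
\tau_{\gamma_1} \otimes \tau_{\gamma_2} \in \cG.
\end{equation}

{\em Step 1: a vanishing.}
Put $\delta = \alpha(\gamma)$, $N = N(\gamma)$ and $\cM = \cM_2(\gamma, \delta, N)$.
Let $\bC^*$ act on the framing with weights $u$ and $0$. With $G$ the universal sheaf, define equivariant classes
$$J_k(h) = -k!\int_S \ch_{k+1}(G|_{\tS}) \cdot h, \qquad k \geq 0.$$
For a rank one sheaf $\cO(D) \otimes I_Z$ the same formula gives $J_0(h) = (h, D|_S)$.
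For $k \geq 1$ it gives the previous classes, because $Z$ misses a general point of $\tS$.
Consider
$$\Phi(f) = \int_{[\cM]^{\vir}}\exp\Big(\sum_{k \geq 1} J_k(f_k)\Big)\Big|_{u=1}.$$
By Propositions \ref{prop:Proper} and \ref{prop:Virtual},
$\Phi$ has no terms of degree less than $2N - (\delta, \delta)/2$.

{\em Step 2: localization.}
We apply the virtual localization formula
$[\cM]^{\vir} = \sum_F [F]^{\vir}/e(N_F^{\vir})$ \cite{Gra-Pan}.
By \cite{AKLPR} it holds for any quasi-smooth Deligne--Mumford stack of finite type.

At a fixed point, a finite cover of $\bC^*$ acts on $\tY$ through a cocharacter of $\mathrm{Aut}(\tY)$, and $G$ is equivariant.
The action on $\tS$ is trivial.
So $G|_{\tS}$ splits into two rank one sheaves $I_{\xi_i}(\alpha_i)$ of weights $u$ and $0$.
Here $\alpha_i \in Q$, and $\xi_i$ is a finite subscheme, say of length $n_i$. We have
$$\alpha_1 + \alpha_2 = \delta, \qquad n_1 + n_2 + \tfrac{1}{2}(\alpha_1, \alpha_1) + \tfrac{1}{2}(\alpha_2, \alpha_2) = N.$$
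The class $J_k$ restricts to $\sum_{j=0}^k \binom{k}{j}u^{k-j}J_j^{(1)} + J_k^{(2)}$.
Hence $\Phi$ is the series (\ref{eqn:Phi}) for $\rho = \sum_F \rho_F$, where
$$\rho_F(t, t') = \int_{[F]^{\vir}}\frac{\exp\big(\sum_k J^{(1)}_k(t_k) + J^{(2)}_k(t'_k)\big)}{e(N_F^{\vir})}\Big|_{u=1}
\in V[\alpha_1] \otimes V[\alpha_2].$$
The degree of the polynomial $\rho_F$ is at most the virtual dimension of $F$.

The invariant part of the right side of (\ref{eqn:Duality}) has rank $2n_1 + 2n_2$.
So the invariant part of $\mathsf{T}$ has rank $n_1 + n_2$.
At an expansion with $k$ bubbles, the tangent complex of $\cT$ consists of $k$ infinitesimal automorphisms, which are invariant,
and $k$ smoothing parameters, which are all invariant only if the cocharacter is trivial.
Thus $F$ has virtual dimension $n_1 + n_2$ if the cocharacter is trivial, and smaller virtual dimension otherwise.
It follows that $\rho$ has weight at most $N$,
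and that only the components with trivial cocharacter contribute to $\rho_N$.

{\em Step 3: the components with trivial cocharacter.}
Their union $F_0$ parametrizes sums $G_1 \oplus G_2$ of rank one sheaves on a common expansion,
such that on each bubble at least one $G_i$ is not a pull-back from the base of the bubble.

Let $\cT'$ be the stack of expansions with two contractions to smaller expansions,
such that no bubble is contracted by both; compare \cite{Abr-Fan}.
Forgetting the contractions gives an \'etale map $\cT' \to \cT$.
The map $\cT' \to \cT \times \cT$ is representable, proper and birational.
Locally it is the toric morphism which subdivides a product of two cones $\{0 \leq y_1 \leq \dots \leq y_k\}$
according to the relative order of all the coordinates.
Pulling back and taking the direct sum defines a map
$$\bigsqcup_{\gamma_1 + \gamma_2 = \gamma}(\cM_1(\gamma_1) \times \cM_1(\gamma_2)) \times_{\cT \times \cT} \cT' \to F_0.$$
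It is an equivalence on geometric points: its inverse contracts, for each $i$, the bubbles on which $G_i$ is a pull-back.
Pull-back along a contraction preserves $R\Hom(G_i, G_i(-\tP))$.
So the map identifies the obstruction theories, and it is an isomorphism.
Virtual classes push forward under a proper birational base change (Costello's formula \cite{Her-Wis}).
Hence $[F_0]^{\vir}$ pushes forward to the sum of the classes $[\cM_1(\gamma_1)]^{\vir} \times [\cM_1(\gamma_2)]^{\vir}$.

The virtual normal bundle of $F_0$ has weights $\pm u$.
Its part of weight $-u$ is $R\Hom(G_1, G_2(-\tP))[1]$, of rank
$$\nu = 1 - \chi(G_1, G_2) = -\chi(\gamma_1, \cO) - \chi(\cO, \gamma_2) - \chi(\gamma_1, \gamma_2).$$
To see that the Euler form may be computed on $Y$, write $G_i = p^*\cO(D_i) \otimes I_{Z_i}$.
Then use $\chi(\cO_{Z_1}, \cO_{Z_2}) = 0$ and $\omega_{\tY} \cdot Z_1 = -n_1 = K_Y \cdot \beta_1$.
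In top degree only the leading term $(-1)^{\nu}$ of $1/e(N^{\vir})$ contributes. Therefore
$$\rho_N = \sum_{\gamma_1 + \gamma_2 = \gamma}(-1)^{\nu}\,\tau_{\gamma_1} \otimes \tau_{\gamma_2}.$$

{\em Step 4: signs.}
By Steps 1 and 2, Lemma \ref{lm:Polynomial} applies to $\rho$. It gives
$$\sum_{\gamma_1 + \gamma_2 = \gamma}(-1)^{\nu + N(\gamma_2)}\epsilon(\alpha(\gamma_1), \alpha(\gamma_2))\,
\tau_{\gamma_1} \otimes \tau_{\gamma_2} \in \cG.$$
By (\ref{eqn:Euler}), $\nu + N(\gamma_2) \equiv \chi(\gamma_1, \gamma_2) + \chi(\gamma, \cO)$ modulo $2$.
The last term depends only on $\gamma$, so (\ref{eqn:Goal}) follows.
\end{proof}

\begin{remark}
All ADE types occur.
Let $S$ be a rational surface with an ADE configuration of $(-2)$-curves, and let $S \to \overline{S}$ be its contraction.
Start from $S \times \bP^1 \to \overline{S} \times \bP^1$ and the divisor $S \times \{0\}$.
Conditions (i)--(iii) are preserved when one blows up a smooth curve in the divisor and passes to the strict transform.
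This may be repeated any number of times, with any choice of curves.
Each blowup of a curve of the configuration adds a contracted divisor to (\ref{eqn:TauDef}).
In types $D$ and $E$ these pairs are not toric.
\end{remark}

\subsection{Descendent invariants}

Let $\iota: S \to Y$ be the inclusion.
Define $\tau_Y$ in the same way as $\tau_{Y/S}$, but with the absolute Hilbert schemes $I_m(Y, \beta)$ and the descendent classes
$$J_k(h) = k!\int_Y \ch_{k+1}(\cO_{\cZ}) \cdot \iota_*h,$$
where now $\cZ$ is the universal subscheme of $Y$.

\begin{theorem} \label{thm:Desc}
The descendent series $\tau_Y$ is a $\tau$-function of type $Q$.
\end{theorem}

\begin{proof}
Repeat Section \ref{sec:Framed} and the proof of Theorem \ref{thm:Main}, expanding along $P$ only.
Then $S$ is not a special divisor, and $G|_S$ means the derived restriction.
In Proposition \ref{prop:Proper} there are no bubbles over $S$ to consider.
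In Step 2 the restriction of $G$ to $Y$ splits into two rank one sheaves.
We define $\alpha_i$ and $n_i$ by their Chern characters on $S$.
The rest of the argument uses only these Chern characters, so it is unchanged.
\end{proof}

\section{Toric Fano Surfaces and KP Hierarchy}
\label{sec:Fano}

\subsection{The invariants}

Let $X$ be a smooth toric Fano surface, $D \subset X$ an irreducible toric divisor, and $L = K_X + D$.
Then $L \cdot D = -2$, and $L \cdot D' = K_X \cdot D' + D \cdot D' \leq 0$ for every other toric curve $D'$.
So $-L$ is nef.
It is the sum of the other toric curves, so $K_X \cdot L \geq 3$ and $L^2 = K_X \cdot L - 2 > 0$.

Let $\beta \neq 0$ be a curve class on $X$, and $\mu$ a partition of $D \cdot \beta$.
Let $\Mbar_g(X/D, \beta, \mu)$ be the moduli space of connected relative stable maps with labeled contact points.
Let $\varpi$ be its universal curve, $f$ the map to $X$, and $\Delta$ the divisor of contact points.
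Following the examples in \cite{Zho}, define
\begin{eqnarray*}
&& K_{g, \beta, \mu} = \frac{1}{|\mathrm{Aut}(\mu)|}\int_{[\Mbar_g(X/D, \beta, \mu)]^{\vir}}
e\big(R^1\varpi_*(f^*L \otimes \cO(-\Delta))\big), \\
&& K^{\bullet}(\lambda; v; p) = \exp\Big(\sum_{g, \beta, \mu}\lambda^{2g-2+l(\mu)}K_{g, \beta, \mu}\,v^{\beta}p_{\mu}\Big).
\end{eqnarray*}
The line bundle $f^*L(-\Delta)$ has negative degree, and nonpositive degree on every component.
So the sheaf in the integrand is a vector bundle. Its rank is the virtual dimension $g - 1 - L \cdot \beta + l(\mu)$.

\subsection{Zhou's conjecture for one divisor}

\begin{theorem} \label{thm:Fano}
The series $K^{\bullet}(\lambda; v; p)$ is a $\tau$-function of the KP hierarchy in the variables $s_k = 2\sqrt{-1}\,p_k/k$.
Let $K^{\bullet}_m$ be obtained from it by the substitution $v^{\beta} \mapsto e^{\sqrt{-1}m\lambda L \cdot \beta}v^{\beta}$.
Then, up to factors independent of $p$, the sequence $\{K^{\bullet}_m\}$ solves the Toda chain hierarchy. In particular,
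\begin{equation} \label{eqn:FanoToda}
\frac{\partial^2 \log K^{\bullet}}{\partial p_1^2}
= 4(-1)^{L^2+1}\,v^{-L}\,\frac{K^{\bullet}_1K^{\bullet}_{-1}}{(K^{\bullet})^2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $Y$ be the $\bP^1$-bundle which compactifies the total space of $L$,
with zero section $X$ and section at infinity $X_{\infty}$.
Let $S$ be the preimage of $D$. Then $K_Y + S = -2X_{\infty}$.
Since $-L$ is nef and big, the toric divisor $X_{\infty}$ defines a birational contraction $\pi$, and (i)--(iii) hold.
The contracted divisors are the multiples of $X$, and the contracted curve classes are those of $X$.
The only contracted curve in $S$ is $D$. So $Q = \bZ\alpha$ with $\alpha = [D]$, and
\begin{equation} \label{eqn:Sectors}
\tau_{m\alpha} = x^{\gamma_m}Z(t; q, (-q)^{mL}v), \qquad \gamma_m = [\cO(mX)] - [\cO].
\end{equation}

Consider the connected Gromov--Witten invariants of $Y/S$ in a contracted class $\beta$,
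with $[D] \in H^2(S)$ inserted at each contact point.
Localize with respect to the scaling of $L$. A fixed map lies over $X$ or over $X_{\infty}$.
In the second case $L \cdot \beta = 0$, so there is a contact point, and the insertion vanishes.
In the first case the virtual normal bundle is $R\varpi_*f^*L$,
and the insertions give the Euler class of the restriction of $f^*L$ to $\Delta$.
So these invariants are the $K_{g, \beta, \mu}$.

The pair $(Y, S)$ is toric, so the relative correspondence of \cite{MNOP} holds for it by \cite{Mau-Ran}.
Since $-K_Y \cdot \beta = |\mu|$, it reads
$$(-\sqrt{-1}\lambda)^{l(\mu)}Z'_{GW}(Y/S; \lambda)_{\beta, \mu} = (-q)^{-|\mu|/2}Z'_{DT}(Y/S; q)_{\beta, \mu},
\qquad -q = e^{\sqrt{-1}\lambda}.$$
Here the primes remove the degree zero contributions,
and the right side is defined by the class $\prod_i \fa_{-\mu_i}([D]) \cdot 1/(|\mathrm{Aut}(\mu)|\prod_i \mu_i)$.
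By Lemma \ref{lm:Nakajima}, for $t_k = s_k\alpha/2$ the series $Z$ equals its degree zero part times $K^{\bullet}$, with
$$p_k = \frac{\sqrt{-1}}{2}\big(-(-q)^{1/2}\big)^k\,ks_k.$$
The substitutions $s_k \mapsto c^ks_k$ and $s_k \mapsto -s_k$ preserve the KP hierarchy.
They preserve the Toda chain hierarchy after the $\tau_{m\alpha}$ are rescaled.
So the first two assertions follow from Theorem \ref{thm:Main}, (\ref{eqn:Sectors}) and Section \ref{sec:Tau}.

Finally, Riemann--Roch on $X$ gives $x^{\gamma_1 + \gamma_{-1}} = qv^{-L}$ and $\chi(\gamma_1, \gamma_{-1}) = -L^2 - 1$.
Also $\partial^2/\partial s_1^2 = (q/4)\,\partial^2/\partial p_1^2$.
Hence (\ref{eqn:Toda}) and (\ref{eqn:Product}) give (\ref{eqn:FanoToda}).
\end{proof}

\subsection{A conjecture for two divisors}

Suppose instead that $\pi$ maps $Y$ onto a normal surface, with general fiber $\bP^1$.
Let $S^+$ and $S^-$ be disjoint smooth divisors which map birationally onto this surface,
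such that $K_Y + S^+ + S^-$ is pulled back from it.
Then $S^+$ and $S^-$ have the same root lattice,
and the relative invariants define an operator $\mathsf{Z}$ on $V$.
Our argument does not apply, because condition (b) is no longer open in rank two.
We expect the following analogue of the $2$-Toda hierarchy.

\begin{conjecture}
With suitable signs, $\mathsf{Z} \otimes \mathsf{Z}$ commutes with the Casimir operator of $\hat{\fg}$ on $V \otimes V$.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Abr-Fan}
D. Abramovich, B. Fantechi,
{\em Orbifold techniques in degeneration formulas},
Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 16} (2016).

\bibitem{ADKMV}
M. Aganagic, R. Dijkgraaf, A. Klemm, M. Mari\~no, C. Vafa,
{\em Topological strings and integrable hierarchies},
Comm. Math. Phys. {\bf 261} (2006).

\bibitem{Ale}
A. Alexandrov,
{\em KP integrability of triple Hodge integrals. I},
Commun. Number Theory Phys. {\bf 15} (2021).

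\bibitem{AKLPR}
D. Aranha, A. A. Khan, A. Latyntsev, H. Park, C. Ravi,
{\em Virtual localization revisited},
arXiv:2207.01652.

\bibitem{Den-Zho}
F. Deng, J. Zhou,
{\em Fermionic gluing principle of the topological vertex},
arXiv:1204.5067.

\bibitem{Fre-Kac}
I. Frenkel, V. Kac,
{\em Basic representations of affine Lie algebras and dual resonance models},
Invent. Math. {\bf 62} (1980).

\bibitem{Gra-Pan}
T. Graber, R. Pandharipande,
{\em Localization of virtual classes},
Invent. Math. {\bf 135} (1999).

\bibitem{Her-Wis}
L. Herr, J. Wise,
{\em Costello's pushforward formula: errata and generalization},
arXiv:2103.10348.

\bibitem{Joy}
D. Joyce,
{\em Enumerative invariants and wall-crossing formulae in abelian categories},
arXiv:2111.04694.

\bibitem{Kac}
V. Kac,
{\em Vertex algebras for beginners}, second edition,
Amer. Math. Soc., 1998.

\bibitem{Kac-Leu}
V. Kac, J. van de Leur,
{\em The $n$-component KP hierarchy and representation theory},
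J. Math. Phys. {\bf 44} (2003).

\bibitem{Kac-Wak}
V. Kac, M. Wakimoto,
{\em Exceptional hierarchies of soliton equations},
Proc. Sympos. Pure Math. {\bf 49}, Part 1 (1989).

\bibitem{Kaz}
M. Kazarian,
{\em KP hierarchy for Hodge integrals},
Adv. Math. {\bf 221} (2009).

\bibitem{Kon}
M. Kontsevich,
{\em Intersection theory on the moduli space of curves and the matrix Airy function},
Comm. Math. Phys. {\bf 147} (1992).

\bibitem{Li-Wu}
J. Li, B. Wu,
{\em Good degeneration of Quot-schemes and coherent systems},
Comm. Anal. Geom. {\bf 23} (2015).

\bibitem{LQW}
W.-P. Li, Z. Qin, W. Wang,
{\em Stability of the cohomology rings of Hilbert schemes of points on surfaces},
arXiv:math/0107139.

\bibitem{MNOP}
D. Maulik, N. Nekrasov, A. Okounkov, R. Pandharipande,
{\em Gromov--Witten theory and Donaldson--Thomas theory, II},
Compos. Math. {\bf 142} (2006).

\bibitem{Mau-Obl}
D. Maulik, A. Oblomkov,
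{\em Donaldson--Thomas theory of $\mathcal{A}_n \times \bP^1$},
Compos. Math. {\bf 145} (2009).

\bibitem{Mau-Oko}
D. Maulik, A. Okounkov,
{\em Quantum groups and quantum cohomology},
arXiv:1211.1287.

\bibitem{Mau-Ran}
D. Maulik, D. Ranganathan,
{\em The GW/PT conjectures for toric pairs},
arXiv:2603.07772.

\bibitem{Nak}
H. Nakajima,
{\em Quiver varieties and Kac--Moody algebras},
Duke Math. J. {\bf 91} (1998).

\bibitem{Nak-Yos}
H. Nakajima, K. Yoshioka,
{\em Instanton counting on blowup. I},
Invent. Math. {\bf 162} (2005).

\bibitem{Flux}
{\em Nonperturbative topological recursion, all flux topological vertex, and ADKMV conjecture for toric Calabi--Yau 3-orbifolds},
arXiv:2612.50491.

\bibitem{Oko}
A. Okounkov,
{\em Lectures on K-theoretic computations in enumerative geometry},
arXiv:1512.07363.

\bibitem{WYZ1}
Z. Wang, C. Yang, J. Zhou,
{\em On a proof of the ADKMV conjecture -- $3$-KP integrability of the topological vertex},
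arXiv:2401.12726.

\bibitem{WYZ2}
Z. Wang, C. Yang, J. Zhou,
{\em Total partition function with fermionic number fluxes of local toric Calabi--Yau threefold and KP integrability},
arXiv:2511.10082.

\bibitem{Wit}
E. Witten,
{\em Two-dimensional gravity and intersection theory on moduli space},
Surveys in Differential Geometry {\bf 1} (1991).

\bibitem{Zho}
J. Zhou,
{\em Hodge integrals and integrable hierarchies},
arXiv preprint, October 2003.

\end{thebibliography}

\end{document}
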